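# Sharp small ball and hypercontractive inequalities for polynomials of Gaussian vectors

Claude

*Autonomous unpublished manuscript*

*AMS Subject Classification:* Primary 60E15, 60G15. Secondary 60E07, 41A17, 52A40.

**Summary:** We find the exact lower bound for the growth of the distribution function of the norm of a Gaussian polynomial of degree $d$. In every dimension, and for coefficients in any normed space, the extremal case is the Chebyshev polynomial of one Gaussian variable. The case $d=1$ contains the S-inequality, which receives a short new proof, and the general case gives the sharp Gaussian form of the Carbery–Wright inequality. We also compare the $L_q$ and $L_p$ norms of such polynomials with the constant $(2q/p-1)^{d/2}$, whose base is optimal for all $0<p<q<\infty$.

## Section 1. Introduction.

This paper contains two inequalities for $W=\|Q(X)\|$. Here $X$ is a Gaussian vector in $\mathbb R^n$, not necessarily centered, and $Q$ is a polynomial of degree at most $d$ with coefficients in a normed space. Let $g$ be a standard normal variable, let $\Psi(a)=P(|g|\le a)$, and let $T_d$ be the Chebyshev polynomial. The first inequality (Theorem 4.1) says that for $t\ge1$,
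$$P(W\le u)\ge\Psi(a)\quad\Longrightarrow\quad P\big(W\le T_d(t)\,u\big)\ge\Psi(ta).\tag{1.1}$$
Equality holds for all $t$ when $W=u|T_d(g/a)|$. The second (Theorem 5.1) says that for $0<p<q<\infty$,
$$\|W\|_q\le\Big(\frac{2q}{p}-1\Big)^{d/2}\|W\|_p.\tag{1.2}$$
For no pair $p,q$ can $2q/p-1$ be replaced by a smaller number independent of $d$. Three lines of earlier work lead to these statements.

The first begins with Hitczenko, Kwapień, Li, Schechtman, Schlumprecht and Zinn (1996), cited below as HKLSSZ. They showed that comparison of moments for minima of independent copies of a random variable amounts to regularity of its small ball probabilities. They verified this regularity for norms of symmetric Gaussian and stable vectors, and asked for sharp versions. In the Gaussian case the sharp version is the S-conjecture, which is (1.1) for centered $X$ and linear $Q$. Latała and Oleszkiewicz (1999) proved it by Ehrhard symmetrization and a delicate analysis in the plane.

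For $d\ge2$ the sets $\{\|Q\|\le u\}$ need be neither convex nor symmetric. We therefore prove an S-inequality for arbitrary Borel sets (Theorem 3.2). The theorem of Latała and Oleszkiewicz is not used, and follows as a special case.

The second line is the study of polynomials under log-concave measures. Carbery and Wright (2001) proved that $P(W\le\varepsilon\|W\|_2)\le Cd\,\varepsilon^{1/d}$. The dilation inequality of Nazarov, Sodin and Volberg (2003), developed further by Bobkov and Nazarov (2008) and Fradelizi (2009), gives
$$P\big(W>T_d(t)u\big)\le P(W>u)^{(t+1)/2}.$$
These results hold for all log-concave measures and are not sharp for Gaussian ones. Inequality (1.1) is the exact Gaussian counterpart. In particular it replaces the factor $d$ of Carbery and Wright by $\sqrt{8d/\pi}$, which has the right order.

The third line is the comparison of moments on Wiener chaos; see Janson (1997). For real $Q$ and $p=2$, (1.2) is the familiar consequence of Nelson's theorem, and it extends to even $p$ by taking powers of $Q$. Larsson-Cohn (2002) found the optimal base for *homogeneous* chaos when $p\ge2$. For the remaining exponents, and for general vector coefficients, the optimal base in (1.2) appears to have been unknown.

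For example, the classical estimate for real $Q$ with $p=1$, $q=2$ has the constant $e^d$. Working on the discrete cube, Eskenazis and Ivanisvili (2020) lowered the base to $2.69\ldots$. As we recall it, Ivanisvili and Xie (2026) place the base for the cube between $\sqrt3$ and about $2.41$, so we claim no novelty for the lower bound at this pair. By (1.2), the Gaussian base is exactly $\sqrt3$.

The proof of (1.1) uses localization in the sense of Lovász and Simonovits (1993), but with needles that are themselves Gaussian. The underlying idea comes from the stochastic localization of Eldan (2013). It is known that this process can be steered so as to end in needles; see Klartag (2018) and Kook and Vempala (2025, Section 4.2). We give a direct variational proof of the version we need. The new ingredients are a dilation of sets defined by logarithmic length along rays, and the solution of the resulting problem on the line. The proof of (1.2) combines the variational formula of Boué and Dupuis (1998) and Borell (2000) with analytic continuation in the amplitude of the drift.

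Section 2 fixes notation and proves four one-dimensional lemmas. Section 3 treats localization and dilation of sets. Sections 4 and 5 prove (1.1) and (1.2). Section 6 applies (1.1) to iterated maxima and minima and to stable chaos; the case $d=1$ answers Conjectures 7.3 and 7.5 of HKLSSZ. Section 7 lists some questions.

## Section 2. Notation and some basic lemmas.

All normed spaces are real, and $d\ge1$. We write $\gamma$ and $\varphi$ for the law and density of $g$, and $G$ for a standard Gaussian vector in $\mathbb R^n$. As usual, $\|W\|_p=(E|W|^p)^{1/p}$. Recall that $T_d(\cos x)=\cos dx$, and that $T_d(t)\le2^{d-1}t^d$ for $t\ge1$.

Let $\mathcal W_d$ be the class of limits in distribution of variables $\|Q(G)\|$ with $\deg Q\le d$, the dimension and the normed space being arbitrary. It contains the variables considered in Section 1. It also contains the norms of Wiener chaoses of order at most $d$ in separable Banach spaces.

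For $t>1$ put
$$L(t)=\log\frac{t+1}{t-1},\qquad S_t(x)=\Psi\big(t\,\Psi^{-1}(x)\big),\quad 0\le x\le1 .$$
Since $S_t'(\Psi(a))=t\varphi(ta)/\varphi(a)$ decreases in $a$, the function $S_t$ is concave. It vanishes at $0$, so it is subadditive.

**Definition 2.1.** *For a Borel set $A\subset\mathbb R^n$ and $t>1$, let $A_t$ be the set of $x\in\mathbb R^n$ such that*
$$\int_0^\infty 1_A(x+sv)\,\frac{ds}{s}\ge L(t)\quad\text{for some }v\in\mathbb R^n.$$

Taking $v=0$ shows that $A\subset A_t$. If $A$ is compact and convex, the condition says that $x=y+\theta(y-z)$ with $y,z\in A$ and $0\le\theta\le(t-1)/2$. Thus $A_t=tA$ when $A$ is compact, convex and symmetric.

The first lemma is a Remez inequality for logarithmic length. Its proof adapts the interpolation proof of the classical Remez inequality; see Bojanov (1993).

**Lemma 2.2.** *If $\deg Q\le d$ and $\|Q\|\le u$ on $A$, then $\|Q\|\le T_d(t)u$ on $A_t$.*

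**Proof.** Fix $x\in A_t$, a corresponding $v$, and $\tau>t$. There is a compact $E\subset(0,\infty)$ with $x+Ev\subset A$ and $\int_E ds/s\ge L(\tau)$.

Put $s_j=\tau-\cos(j\pi/d)$ for $0\le j\le d$, so that $\log(s_d/s_0)=L(\tau)$. Let $y_0=\min E$. For $j\ge1$, let $y_j$ be the least $y$ with $\int_{E\cap(0,y]}ds/s=\log(s_j/s_0)$. Then $y_j\in E$, and $y_j/y_i\ge s_j/s_i>1$ for $i<j$. Hence
$$|1-y_i/y_j|\ge|1-s_i/s_j|\qquad\text{for all }i\ne j.$$
Lagrange interpolation of $s\mapsto Q(x+sv)$ at the points $y_j$ gives
$$\|Q(x)\|\le u\sum_i\prod_{j\ne i}|1-y_i/y_j|^{-1}\le u\sum_i\prod_{j\ne i}|1-s_i/s_j|^{-1}=u\,T_d(\tau).$$
The last equality is the interpolation formula at $s=0$ for $T_d(\tau-s)$, which takes the value $(-1)^i$ at $s_i$. Let $\tau\downarrow t$. ∎

**Lemma 2.3.** *For $c\in\mathbb R$, $h>0$ and $t>1$,*
$$\gamma([c-th,c+th])\ge S_t\big(\gamma([c-h,c+h])\big).$$

**Proof.** Write $\gamma([c-h,c+h])=\Psi(a)$ and $\sigma=h/a$. Let
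$$D(s)=P(|g-c|\le s)-P(\sigma|g|\le s).$$
Then $D(0)=D(h)=D(\infty)=0$, and we must show that $D(th)\ge0$.

The ratio of the densities of $|g-c|$ and $\sigma|g|$ at $s>0$ is
$$\sigma e^{-c^2/2}\cosh(cs)\exp\big((\sigma^{-2}-1)s^2/2\big).$$
Its logarithm is a concave function of $s^2$, because $\tanh(x)/x$ decreases on $(0,\infty)$. So $\{D'\ge0\}$ is a nonempty interval, with endpoints $0\le s_1\le s_2\le\infty$.

On $(0,s_1]$ we have $D<0$, so $h>s_1$. Between $s_1$ and $s_2$ the function $D$ is nondecreasing, and beyond $s_2$ it decreases to $0$. Therefore $D\ge0$ on $[h,\infty)$. ∎

**Lemma 2.4.** *Let $J=(x_0,x_1)$ be an open interval, possibly unbounded, and let $E\subset J$ be compact. If no finite endpoint of $J$ belongs to $E_t$, then $\gamma(J)\ge S_t(\gamma(E))$.*

**Proof.** We may assume that $\gamma(E)>0$ and $J\ne\mathbb R$. For $I\subset J$ put
$$\lambda(I)=\int_I\frac{dy}{y-x_0},\qquad\rho(I)=\int_I\frac{dy}{x_1-y},$$
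where an infinite endpoint gives the value $0$. By hypothesis, $\lambda(E)\le L(t)$ and $\rho(E)\le L(t)$.

If $I$ is an interval with center $c$ and half-length $h$, then $\lambda(I)\le L(t)$ means $c-th\ge x_0$, and $\rho(I)\le L(t)$ means $c+th\le x_1$. By Lemma 2.3 it is enough to find a bounded interval $I\subset J$ with
$$\gamma(I)=\gamma(E),\qquad\lambda(I)\le L(t),\qquad\rho(I)\le L(t).\tag{2.1}$$

Suppose first that $J$ is bounded. For $0\le\kappa\le1$ let
$$w_\kappa(y)=\frac{\kappa}{y-x_0}+\frac{1-\kappa}{x_1-y}.$$
A sum of log-convex functions is log-convex, so $\varphi/w_\kappa$ is strictly log-concave on $J$. Since $0<\gamma(E)<\gamma(J)$, there is a unique $c_\kappa>0$ for which the interval $I_\kappa=\{y\in J:\varphi(y)>c_\kappa w_\kappa(y)\}$ has measure $\gamma(E)$. Integrating the inequality $(1_{I_\kappa}-1_E)(\varphi-c_\kappa w_\kappa)\ge0$ over $J$, we get
$$\int_{I_\kappa}w_\kappa\le\int_Ew_\kappa\le L(t).\tag{2.2}$$
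Hence the sets $\{\kappa:\lambda(I_\kappa)\le L(t)\}$ and $\{\kappa:\rho(I_\kappa)\le L(t)\}$ cover $[0,1]$. The first contains $1$ and the second contains $0$.

Both sets are closed. Indeed, the distribution of $\varphi/w_\kappa$ under $\gamma|_J$ has no atoms and no gaps, and depends continuously on $\kappa$. So $c_\kappa$ is continuous, $1_{I_{\kappa'}}\to1_{I_\kappa}$ almost everywhere as $\kappa'\to\kappa$, and Fatou's lemma applies. By connectedness the two sets meet, which gives (2.1).

If $J$ is unbounded, we may assume by symmetry that $x_1=\infty$. Then $I_1$ is a bounded interval, and (2.2) with $\kappa=1$ gives (2.1). ∎

The last lemma is a form of the Bernstein–Walsh inequality.

**Lemma 2.5.** *For $0<r<1$ there is a bounded real random variable $\zeta$ with $E\zeta^2=2r^2/(1+r^2)$ such that, whenever $\deg Q\le d$ and $x,v\in\mathbb R^n$,*
$$\log\|Q(x+v)\|\le E\log\|Q(x+\zeta v)\|+d\log(1/r).$$

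**Proof.** Let $e^{i\Theta}$ be distributed according to the harmonic measure of the unit disc at the point $r$. Put $\zeta=2\cos\Theta/(r+r^{-1})$. Since $E\cos2\Theta=r^2$, the second moment is as stated.

Choose a functional $\xi$ of norm one with $\xi(Q(x+v))=\|Q(x+v)\|$, and let $R(s)=\xi(Q(x+sv))$. The function
$$w\longmapsto w^dR\Big(\frac{w+w^{-1}}{r+r^{-1}}\Big)$$
is a polynomial, so the logarithm of its modulus is subharmonic. Evaluating at $w=r$ gives $\log|r^dR(1)|\le E\log|R(\zeta)|$. ∎

## Section 3. Gaussian localization and dilations of Borel sets.

**Proposition 3.1.** *Let $\mu$ be a Gaussian measure on $\mathbb R^n$. Let $f_1,f_2$ be upper semicontinuous functions, bounded in absolute value by a polynomial. If $\int f_i\,d\mu>0$ for $i=1,2$, then there are $m,v\in\mathbb R^n$ such that $Ef_i(m+gv)>0$ for $i=1,2$.*

**Proof.** Let $\mu$ have mean $m_0$ and covariance $\Sigma_0$. For $m\in\mathbb R^n$ and $0\le\Sigma\le\Sigma_0$, put $X=m+\Sigma^{1/2}G$ and
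$$F_i(m,\Sigma)=E\tilde f_i(X)-\delta\operatorname{tr}\Sigma,\qquad\text{where }\tilde f_i(x)=f_i(x)-\delta e^{|x|}.$$
Fix $\delta>0$ so small that $F_i(m_0,\Sigma_0)>0$ for $i=1,2$.

By Fatou's lemma, $F_1$ and $F_2$ are upper semicontinuous. Since $Ee^{|X|}\ge e^{|m|}$, they tend to $-\infty$ as $|m|\to\infty$, uniformly in $\Sigma$. So $\min(F_1,F_2)$ attains a positive maximum, at $(m,\Sigma)$ say. It suffices to show that $\Sigma$ has rank at most one.

Suppose the rank is at least two. Then the range of $\Sigma$ contains a unit vector $e$ with
$$E\tilde f_1(X)\langle G,e\rangle=0,\qquad E\tilde f_2(X)\langle G,e\rangle\ge0.$$
The first condition is one linear equation, and the second is arranged by changing the sign of $e$. Put $v=\Sigma^{1/2}e\ne0$.

For $0<\varepsilon<1/2$, give the coordinate $\langle G,e\rangle$ the law $N(\varepsilon,1-\varepsilon^2)$ instead of $N(0,1)$. This turns $(m,\Sigma)$ into the admissible pair $(m+\varepsilon v,\Sigma-\varepsilon^2vv^T)$. The density of the new law with respect to $\gamma$ is
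$$k_\varepsilon(s)=\frac1{\sqrt{1-\varepsilon^2}}\exp\Big(\frac{s^2}2-\frac{(s-\varepsilon)^2}{2(1-\varepsilon^2)}\Big).$$
Its Taylor expansion in $\varepsilon$ has no quadratic term, and $|k_\varepsilon(s)-1-\varepsilon s|\le C\varepsilon^3e^{2|s|}$. Consequently
$$F_i(m+\varepsilon v,\Sigma-\varepsilon^2vv^T)\ge F_i(m,\Sigma)+\delta\varepsilon^2|v|^2-O(\varepsilon^3),\qquad i=1,2.$$
For small $\varepsilon$ this contradicts maximality. ∎

**Theorem 3.2.** *Let $\mu$ be a Gaussian measure on $\mathbb R^n$, not necessarily centered. Let $t>1$, and let $A,B$ be Borel sets with $B\supset A_t$. If $\mu(A)\ge\Psi(a)$, then $\mu(B)\ge\Psi(ta)$.*

**Proof.** Suppose not. After decreasing $a$ slightly we have $\mu(A)>\Psi(a)$ and $\mu(B)<\Psi(ta)$. By regularity of $\mu$ we may shrink $A$ to a compact set and enlarge $B$ to an open set, keeping both inequalities.

Apply Proposition 3.1 to $f_1=1_A-\Psi(a)$ and $f_2=\Psi(ta)-1_B$. We obtain $m,v$ such that the sets
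$$E=\{s:m+sv\in A\},\qquad U=\{s:m+sv\in B\}$$
satisfy $\gamma(E)>\Psi(a)$ and $\gamma(U)<\Psi(ta)$. Here $v\ne0$, since otherwise $E=U=\mathbb R$. Thus $E$ is compact, $U$ is open, and $E_t\subset U$.

Finitely many components $J$ of $U$ meet $E$. For each of them, $E\cap J$ is compact and the finite endpoints of $J$ lie outside $E_t$. Lemma 2.4 and the subadditivity of $S_t$ give
$$\gamma(U)\ge\sum_JS_t\big(\gamma(E\cap J)\big)\ge S_t(\gamma(E))>\Psi(ta),$$
a contradiction. ∎

**Remark 3.3.** For compact, convex, symmetric $A$, and $B=tA$, this is the S-inequality. The set $E$ is then an interval, so only Lemma 2.3 and Proposition 3.1 are needed for that case.

## Section 4. Small balls for Gaussian polynomials.

**Theorem 4.1.** *Let $W\in\mathcal W_d$, $u\ge0$, $a>0$ and $t\ge1$. If $P(W\le u)\ge\Psi(a)$, then*
$$P\big(W\le T_d(t)u\big)\ge\Psi(ta).$$
*For $u>0$, equality holds for every $t$ when $W=u|T_d(g/a)|$.*

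**Proof.** We may take $t>1$. If $W=\|Q(G)\|$, apply Theorem 3.2 to $A=\{\|Q\|\le u\}$ and $B=\{\|Q\|\le T_d(t)u\}$. Lemma 2.2 shows that $B\supset A_t$.

In general, let variables $W_k$ of this form converge to $W$ in distribution. Fix $u'>u$ and $0<a'<a$. For large $k$ we have $P(W_k\le u')\ge\Psi(a')$, and hence $P(W_k\le T_d(t)u')\ge\Psi(ta')$. The last inequality passes to $W$. Now let $u'\downarrow u$ and $a'\uparrow a$.

The equality statement holds because $|T_d(x)|\le T_d(t)$ exactly when $|x|\le t$. ∎

The theorem can be restated in terms of quantiles. For $a>0$ put $\theta(a)=\inf\{u:P(W\le u)\ge\Psi(a)\}$. Then $\theta$ is nondecreasing, $W$ has the law of $\theta(|g|)$, and
$$\theta(ta)\le T_d(t)\,\theta(a),\qquad a>0,\ t\ge1.\tag{4.1}$$

**Corollary 4.2.** *Let $W\in\mathcal W_d$, $u>0$ and $0<b<1$. Put $R(b)=\sqrt{2/\pi}\,\Psi^{-1}(b)/b$. If $P(W\le u)\le b$, then for $0<\varepsilon\le1$,*
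$$P(W\le\varepsilon u)\le2^{1-1/d}R(b)\,\varepsilon^{1/d}\,P(W\le u).$$
*The constant is optimal for every $d$ and $b$.*

**Proof.** We may write $P(W\le u)=\Psi(a)$ with $a>0$. Choose $t\ge1$ with $T_d(t)=1/\varepsilon$; then $1/t\le2^{1-1/d}\varepsilon^{1/d}$. By Theorem 4.1,
$$P(W\le\varepsilon u)\le\Psi(a/t)\le\sqrt{2/\pi}\,a/t\le R(b)\Psi(a)/t.$$
The last step uses that $a/\Psi(a)$ increases.

For optimality take $a=\Psi^{-1}(b)$ and $W=\varepsilon u|T_d(tg/a)|$, and let $\varepsilon\to0$. ∎

**Corollary 4.3.** *Let $W\in\mathcal W_d$.*

*(a) If $P(W\le u)\ge\Psi(a)$ with $a>0$, then $W$ is stochastically dominated by $u\max(1,|T_d(g/a)|)$. This variable belongs to $\mathcal W_d$ and satisfies the same hypothesis.*

*(b) If $\|W\|_2>0$, then for all $\varepsilon>0$,*
$$P\big(W\le\varepsilon\|W\|_2\big)\le\sqrt{8d/\pi}\;\varepsilon^{1/d}.$$

**Proof.** (a) We have $\theta(s)\le u$ for $s\le a$. By (4.1), $\theta(s)\le uT_d(s/a)$ for $s\ge a$. The dominating variable is the norm of a polynomial with values in $\ell_\infty^2$.

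(b) We may assume that $\varepsilon^2\le3/4$, since otherwise the bound exceeds $1$. The probability is then less than $1$; if it is positive, write it as $\Psi(a)$. We have $Eg^{2d}=1\cdot3\cdots(2d-1)\le d^d$, so (a) gives
$$1\le\varepsilon^2\big(1+4^{d-1}d^da^{-2d}\big).$$
Hence $a\le2\sqrt d\,\varepsilon^{1/d}$. Finally, $\Psi(a)\le\sqrt{2/\pi}\,a$. ∎

The order $\sqrt d$ in (b) cannot be improved. To see this, take $W=|g|^d$, let $\varepsilon\to0$, and note that $\|g\|_{2d}\ge\sqrt{d/e}$.

## Section 5. Hypercontractivity of Gaussian polynomials.

Let $(B_s)$ be a standard Brownian motion in $\mathbb R^n$. The formula of Boué and Dupuis (1998) states that for bounded Borel $f$,
$$\log Ee^{f(B_1)}=\sup_vE\Big[f\Big(B_1+\int_0^1v_s\,ds\Big)-\frac12\int_0^1|v_s|^2ds\Big].\tag{5.1}$$
The supremum is over progressively measurable $v$ with $E\int_0^1|v_s|^2ds<\infty$. By monotone convergence, the formula holds for every Borel $f$ that is bounded below.

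In this section $0<p<q<\infty$, and we put
$$r=(2q/p-1)^{-1/2},\qquad\text{so that}\qquad\frac{2r^2}{1+r^2}=\frac pq.\tag{5.2}$$

**Theorem 5.1.** *Every $W\in\mathcal W_d$ satisfies*
$$\|W\|_q\le(2q/p-1)^{d/2}\,\|W\|_p.$$

**Proof.** First let $W=\|Q(B_1)\|$. For $\eta>0$ put $f=\log\max(\|Q\|,\eta)$. Fix a drift $v$ as in (5.1), and write
$$V=\int_0^1v_s\,ds,\qquad H=\frac12E\int_0^1|v_s|^2ds.$$
For each real $z$, formula (5.1) applied to $pf$ and the drift $zv$ gives
$$Ef(B_1+zV)\le\log\|\max(W,\eta)\|_p+z^2H/p.$$

Let $\zeta$ be the variable of Lemma 2.5, independent of everything else. By (5.2), $E\zeta^2=p/q$. Since $f\ge\log\eta$, the inequality of that lemma remains true with $f$ in place of $\log\|Q\|$. Therefore
$$Ef(B_1+V)\le Ef(B_1+\zeta V)+d\log\frac1r\le\log\|\max(W,\eta)\|_p+\frac Hq+d\log\frac1r.$$
Subtract $H/q$ and take the supremum over $v$. By (5.1) applied to $qf$, the left side becomes $\log\|\max(W,\eta)\|_q$. Let $\eta\downarrow0$.

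If variables $W_k$ of this form converge to $W$ in distribution, their medians are bounded. By Corollary 4.3(a), each of their positive moments is bounded in $k$. So the moments converge, and the inequality passes to $W$. ∎

Let $H_k$ be the Hermite polynomials, defined by $e^{yz-z^2/2}=\sum_kH_k(y)z^k/k!$. They satisfy $H_{k+1}=yH_k-kH_{k-1}$.

**Proposition 5.2.** *There is $c=c(p,q)>0$ such that, for every $d$, the variable $W=|H_d(\sqrt{2/p}\,g)|$ satisfies*
$$\|W\|_q\ge c\,d^{-(1+1/p+1/q)/2}\,(2q/p-1)^{d/2}\,\|W\|_p.$$
*Thus the base in Theorem 5.1 is optimal, already for real polynomials of one variable.*

**Proof.** Put $N=(d/e)^{d/2}$. On the circle $|z|=\sqrt d$,
$$\operatorname{Re}(yz-z^2/2)=d/2+y^2/4-(\operatorname{Re}z-y/2)^2.$$
Cauchy's estimate and $d!\le e\sqrt d\,(d/e)^d$ give
$$|H_d(y)|\le e\sqrt d\,N\exp\big(y^2/4-(|y|/2-\sqrt d)_+^2\big).$$
In the integral for $EW^p$, the factor $e^{py^2/4}$ cancels the Gaussian density. Hence
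$$\|W\|_p\le C(p)\,d^{1/2+1/(2p)}N.\tag{5.3}$$

Next let $y\ge2\sqrt d$. For $0\le s\le d$, let $z(s)$ be the larger root of $z(y-z)=s$. It decreases in $s$ and increases in $y$. The recurrence gives, by induction, $H_{k+1}(y)/H_k(y)\ge z(k)$ for $0\le k<d$. Therefore
$$\log H_d(y)\ge\int_0^d\log z(s)\,ds=d\log z(d)+\tfrac12\big(y-z(d)\big)^2,$$
where the equality is an integration by parts.

At $y_0=\sqrt d\,(r+r^{-1})$ we have $z(d)=\sqrt d/r$. The integral increases with $y$, so
$$H_d(y)\ge Nr^{-d}e^{d(1+r^2)/2}\qquad\text{for }y\ge y_0.$$
Put $x_0=\sqrt{p/2}\,y_0$. By (5.2), $x_0^2/2=qd(1+r^2)/2$. Since $P(g\ge x_0)\ge c_1d^{-1/2}e^{-x_0^2/2}$, we get $\|W\|_q\ge c_2\,d^{-1/(2q)}Nr^{-d}$. Compare this with (5.3). ∎

The usual hypercontractive argument gives the lower bound $e^{-2d}/4$ in the next corollary; see O'Donnell (2014, Chapter 9).

**Corollary 5.3.** *If $Q$ is a nonconstant real polynomial of degree at most $d$, then*
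$$P\big(Q(G)>EQ(G)\big)\ge\exp(-d-4d^{1/3}).$$
*The coefficient of $d$ is optimal.*

**Proof.** Put $Y=Q(G)-EQ(G)$, $\delta=d^{-1/3}$ and $q=1+\delta$. Hölder's inequality and Theorem 5.1 give
$$\tfrac12\|Y\|_1=EY_+\le P(Y>0)^{\delta/(1+\delta)}(1+2\delta)^{d/2}\|Y\|_1.$$
Since $\log(1+2\delta)\le2\delta-2\delta^2+8\delta^3/3$, it follows that
$$-\log P(Y>0)\le d+\tfrac13d^{1/3}+\tfrac43+(1+d^{1/3})\log2\le d+4d^{1/3}.$$

For optimality let $x_m$ be the largest zero of $H_m$; it is classical that $x_m\sim2\sqrt m$. The polynomial $H_m(x)^2/(x-x_m)$ has degree $d=2m-1$, and it has mean zero by orthogonality. It is positive with probability $P(g>x_m)=e^{-d+o(d)}$. ∎

## Section 6. Iterated maxima and minima, and stable chaos.

Call $h:\mathbb R_+^n\to\mathbb R_+$ a *lattice polynomial* if it is built from the coordinates by finitely many maxima and minima. Order statistics and iterated maxima and minima are examples.

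We use the theorem of Birnbaum, Esary and Marshall (1966). It says that the property
$$P(Z>ts)\le P(Z>s)^t\qquad\text{for all }s>0,\ t\ge1\tag{6.1}$$
passes from independent nonnegative variables to any lattice polynomial of them.

**Theorem 6.1.** *Let $W_1,\dots,W_n$ be independent copies of $W\in\mathcal W_d$, let $h$ be a lattice polynomial, and put $Y=h(W_1,\dots,W_n)$. Then for $0<p<q<\infty$,*
$$\|Y\|_q\le2^{d-1}\frac{\Gamma(1+dq)^{1/q}}{\Gamma(1+dp)^{1/p}}\,\|Y\|_p.$$

**Proof.** The variable $Y$ has the law of $\theta(Z)$, where $Z=h(|g_1|,\dots,|g_n|)$ and the $g_i$ are independent copies of $g$. The tail of $|g|$ is log-concave, so $|g|$ satisfies (6.1), and hence so does $Z$. Thus $Z=z(\xi)$, where $\xi$ is a standard exponential variable and $z$ is increasing with $z(tx)\le tz(x)$ for $t\ge1$.

Put $\eta=\theta\circ z$ and $\eta^*(x)=\sup_{t\ge1}t^{-d}\eta(tx)$. By (4.1), $\eta\le\eta^*\le2^{d-1}\eta$. Moreover $\eta^*$ is nondecreasing and $\eta^*(x)/x^d$ is nonincreasing.

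Let $U=\eta^*(\xi)$ and $V=c\,\xi^d$, with $c$ chosen so that $EU^p=EV^p$. By the two monotonicity properties there is $x_0$ such that, with $K=cx_0^d$, we have $V\le U\le K$ on $\{\xi<x_0\}$ and $K\le U\le V$ on $\{\xi>x_0\}$. By convexity,
$$V^q-U^q\ge\tfrac qp\,U^{q-p}(V^p-U^p)\ge\tfrac qp\,K^{q-p}(V^p-U^p).$$
So $EU^q\le EV^q$, and the result follows from $E\xi^s=\Gamma(1+s)$. ∎

For $d=1$ the constant is optimal, because $n\min_{i\le n}|g_i|$ converges with all positive moments to an exponential variable. This is Conjecture 7.3 of HKLSSZ, with their $\Gamma(p),\Gamma(q)$ read as $\Gamma(1+p),\Gamma(1+q)$. For centered vectors the argument needs only the theorem of Latała and Oleszkiewicz.

**Theorem 6.2.** *Let $X_1,\dots,X_k$ be independent symmetric $\alpha$-stable vectors in $\mathbb R^n$, where $0<\alpha\le2$. Let $Q(x_1,\dots,x_k)$ be a polynomial of degree at most $d$, with values in a normed space, which is affine in each $x_j$. Put $W=\|Q(X_1,\dots,X_k)\|$. If $P(W\le1)\le b<1$, then*
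$$P(W\le\varepsilon)\le R\,\varepsilon^{1/d}\,P(W\le1),\qquad0<\varepsilon\le1,$$
*where $R$ depends only on $\alpha$, $d$ and $b$.*

**Proof.** For $\alpha<2$ we use LePage's representation; see Ledoux and Talagrand (1991, Chapter 5). It realizes $X_j$ as a conditionally centered Gaussian vector with random covariance $\Sigma_j=\sum_l\tau_l^{-2/\alpha}v_lv_l^T$. Here the $\tau_l$ are Poisson arrival times, and the $v_l$ are bounded i.i.d. vectors independent of them. Different $j$ use independent data. For $\alpha=2$, let $\Sigma_j$ be the covariance of $X_j$.

In both cases, the sum of $N$ independent copies of $\Sigma=(\Sigma_1,\dots,\Sigma_k)$ has the law of $N^{2/\alpha}\Sigma$.

Put $M(\Sigma)=E(W^2\mid\Sigma)^{1/2}$. Since $Q$ is affine in each variable, Jensen's inequality shows that $M$ is nondecreasing in each $\Sigma_j$. For fixed $\Sigma$, the map $s\mapsto Q(sX_1,\dots,sX_k)$ is an $L_2$-valued polynomial of degree at most $d$, and its norm is $M(s^2\Sigma)$. This norm is at most $M(\Sigma)$ on $[-1,1]$, so Lemma 2.2 gives $M(t^2\Sigma)\le(2t)^dM(\Sigma)$ for $t\ge1$.

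Take $t=N^{1/\alpha}$ and independent copies $\Sigma^{(i)}$ of $\Sigma$. Then
$$M\Big(t^{-2}\sum_{i\le N}\Sigma^{(i)}\Big)\ge(2t)^{-d}\max_{i\le N}M(\Sigma^{(i)}).$$
Consequently, for every $\delta>0$ and $N\ge1$,
$$P\big(M\le\delta(2N^{1/\alpha})^{-d}\big)\le P(M\le\delta)^N.\tag{6.2}$$

We may assume that $b\ge1/4$. Choose $\delta^2=1-\sqrt b$ and put $\beta=P(M\le\delta)$. By Markov's inequality, $P(W\le1)\ge\sqrt b\,\beta$. Hence $\beta\le\sqrt b$ and $\beta\le2P(W\le1)$. By (6.2), $M>0$ almost surely, and
$$E\big[M^{-1/d};M\le\delta\big]\le2\delta^{-1/d}\Big(\beta+\sum_{N\ge1}(N+1)^{1/\alpha}\beta^N\Big)\le C(\alpha,d,b)\,P(W\le1).\tag{6.3}$$

Conditionally on $\Sigma$ we have $W\in\mathcal W_d$, so Corollary 4.3(b) gives
$$P(W\le\varepsilon\mid\Sigma)\le2\sqrt d\,(\varepsilon/M)^{1/d}.\tag{6.4}$$
Together with (6.3), this bounds the contribution of $\{M\le\delta\}$. On $\{M>\delta\}$ we have
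$$P(W\le\varepsilon\mid\Sigma)\le4\sqrt d\,(\varepsilon/\delta)^{1/d}\,P(W\le1\mid\Sigma).$$
This follows from (6.4) if $P(W\le1\mid\Sigma)>1/2$, and from Corollary 4.2 otherwise, since $R(1/2)<2$. Taking expectations finishes the proof. ∎

The next statement, with $y=0$, is Conjecture 7.5 of HKLSSZ, who proved it with $t^{\alpha/2}$ in place of $t$.

**Corollary 6.3.** *Let $\nu$ be a symmetric $\alpha$-stable measure on a separable Banach space $F$. Let $B\subset F$ be closed, convex and symmetric, and let $y\in F$. If $\nu(y+B)\le b<1$, then*
$$\nu(y+tB)\le R(\alpha,b)\,t\,\nu(y+B),\qquad0<t\le1.$$

**Proof.** Write $B=\bigcap_{i\ge1}\{|\xi_i|\le1\}$ with $\xi_i\in F^*$. Let $X$ have law $\nu$, and put $W_n=\max_{i\le n}|\xi_i(X-y)|$. For large $n$ we have $P(W_n\le1)\le(1+b)/2$. Apply Theorem 6.2 with $k=d=1$, and let $n\to\infty$. ∎

## Section 7. Final remarks and open problems.

Theorem 5.1 and Proposition 5.2 determine the best constant in (1.2) up to a power of $d$. Its exact value is a question about one variable.

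**Proposition 7.1.** *Fix a normed space $F$. Suppose that $\|W\|_q\le C\|W\|_p$ whenever $W=\|Q(g)\|$ and $Q:\mathbb R\to F$ has degree at most $d$. Then the same inequality holds for $F$-valued polynomials of degree at most $d$ in any number of Gaussian variables.*

**Proof.** A counterexample can be normalized so that $\|W\|_p<1$ and $\|W\|_q>C$. Proposition 3.1, applied to $1-\|Q\|^p$ and $\|Q\|^q-C^q$, then produces a counterexample in one variable. ∎

**Problem 7.2.** *What is the optimal base for real homogeneous chaos when $p<2$?*

The polynomials of Proposition 5.2 lie in a single chaos for all $d$ only when $p=2$.

**Problem 7.3.** *Does (1.2) hold for real polynomials in independent random signs when $p\ge1$?*

It fails for small $p$, since $\prod_{i\le d}(1+\varepsilon_i)$ has moment ratio $2^{d(1/p-1/q)}$.

**Problem 7.4.** *Does Theorem 6.2 hold without the assumption that $Q$ is affine in each variable?*
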